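# Analytic regularity for nonlocal elliptic problems: fixed boundaries, free boundaries and minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the fractional Laplacian in $\mathbb R^n$, or any symmetric stable operator of order $2s$ with a positive analytic kernel. We prove that in an analytic domain, with analytic right-hand side, solutions of the Dirichlet problem have the form $d^s\phi$ with $\phi$ analytic up to the boundary. Acosta, Borthagaray, Bruno and Maas proved this for the fractional Laplacian in dimension one. It follows that weighted polynomial Galerkin methods converge exponentially in every dimension. We also prove that $C^{1,\alpha}$ free boundaries in the nonlocal one-phase problem, and regular free boundaries in the nonlocal obstacle problem, are analytic. Finally, we prove that smooth nonlocal minimal surfaces are analytic.

## 1. Introduction

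Let $n\ge2$, $0<s<1$, and
$$Lu(x)=\mathrm{p.v.}\int_{\mathbb R^n}(u(x)-u(y))K(x-y)\,dy .$$
Throughout, $K$ is even, positive, homogeneous of degree $-n-2s$, and real analytic in $\mathbb R^n\setminus\{0\}$. The main example is $L=(-\Delta)^s$. Write $L^1_{2s}=L^1(\mathbb R^n,(1+|x|)^{-n-2s}dx)$.

Let $B$ be a ball and let $\Omega$ be an open set which, inside $B$, lies locally on one side of its boundary. Let $d$ be the distance to $\partial\Omega$ and $\nu$ the inner unit normal. We study distributional solutions $u\in L^1_{2s}\cap C(B)$ of
$$Lu=f\ \text{ in }\Omega\cap B,\qquad u=0\ \text{ in }B\setminus\Omega,\qquad f\text{ analytic in }B.\tag{1.1}$$

### Previous results

**Fixed boundaries.** Acosta, Borthagaray, Bruno and Maas [ABBM] proved that on an interval the solution of $(-\Delta)^su=f$ with analytic $f$ is an explicit weight times an analytic function. From this they obtained an exponentially convergent solver. Their proof uses an exact diagonalization, which also exists in balls [DKK].

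In general domains $u/d^s$ is Hölder continuous [RS1, RS2, RS3], and it is $C^\infty$ for smooth data [Gr, AR]. The multidimensional solver of [BS] rests on this smooth theory. The weighted analytic estimates of [FMMS] lose a factor $1/d$ with each normal derivative, so they do not give analyticity of $u/d^s$. Interior Gevrey and analytic regularity is studied in [AFV, Bl]. The analytic boundary theory of [BdM] requires the classical transmission property, which $L$ lacks.

**Free boundaries.** In the obstacle problem, regular free boundaries are analytic for $(-\Delta)^s$, by the extension method [KRS]. For general $L$ they are $C^\infty$ [AR].

In the one-phase problem, flat free boundaries are $C^{1,\alpha}$ [RW1]. For $(-\Delta)^s$ they are $C^\infty$, by [DS] when $s=1/2$ and by [Ly] for all $s$. For general $L$, the paper [BRW] proves that $C^{2,\alpha}$ implies $C^\infty$, and leaves the step from $C^{1,\alpha}$ to $C^{2,\alpha}$ to future work.

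**Minimal surfaces.** The nonlocal minimal surfaces of [CRSa] are $C^\infty$ at regular points [BFV]. Whether they are analytic is stated as an open problem in [Di, §2.2].

### New results

**Theorem A.** *If $\partial\Omega\cap B$ is analytic and $u$ solves (1.1), then $u/d^s$ extends analytically across $\partial\Omega\cap B$.*

For the global statement, let $\Omega$ be bounded with analytic boundary. Let $\mathcal A(\overline\Omega)$ be the space of restrictions to $\overline\Omega$ of functions analytic in a neighbourhood. Fix $\omega\in\mathcal A(\overline\Omega)$ with $\omega>0$ in $\Omega$, and with $\omega=0$, $\nabla\omega\neq0$ on $\partial\Omega$. The classical torsion function is one choice. Extend $\omega^s$ by zero.

**Corollary B.** *The map $\phi\mapsto L(\omega^s\phi)|_\Omega$ is a bijection of $\mathcal A(\overline\Omega)$. If $Lu=f\in\mathcal A(\overline\Omega)$ in $\Omega$ and $u=0$ outside $\Omega$, then the Galerkin approximation $u_N$ from the space $\{\omega^sp: p\text{ a polynomial},\ \deg p\le N\}$ satisfies $\|u-u_N\|_{H^s(\mathbb R^n)}\le Ce^{-cN}$ for some $c>0$.*

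**Theorem C.** *Let $u$ solve (1.1), let $\partial\Omega\cap B$ be $C^{1,\alpha_0}$ for some $\alpha_0>0$, and let $x_0\in\partial\Omega\cap B$. Assume one of the following.*

*(a) $u/d^s=Q(x,\nu(x))$ on $\partial\Omega\cap B$, where $Q$ is positive and analytic on $B\times S^{n-1}$.*

*(b) $u\in C^1(B)$, and $t^{-1-s}u(x_0+t\nu(x_0))\not\to0$ as $t\downarrow0$.*

*Then $\partial\Omega$ is analytic near $x_0$.*

Case (a) contains the one-phase problem. There $Q$ is a multiple of $(\int_{S^{n-1}}|\theta\cdot\nu|^{2s}K(\theta)\,d\theta)^{-1/2}$ [RW1], which is analytic in $\nu$, as one sees by rotating $\theta$. So flat free boundaries of minimizers are analytic.

Case (b) applies at regular points of the obstacle problem [CRSe] when the obstacle $\varphi$ is analytic near the point. Here $u$ is the solution minus $\varphi$, and $f=-L\varphi$ is analytic by Lemma 7.

**Theorem D.** *Let $s<1/2$. Let $E\subset\mathbb R^n$ be a measurable set which, inside $B$, is a domain of class $C^{1,\alpha_0}$ with $\alpha_0>2s$. Suppose that*
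$$H_E(x):=\mathrm{p.v.}\int(\mathbf 1_{E^c}-\mathbf 1_E)(y)K(x-y)\,dy=f(x)\quad\text{on }\partial E\cap B,$$
*with $f$ analytic in $B$. Then $\partial E\cap B$ is analytic. In particular, smooth nonlocal minimal surfaces, and smooth surfaces of constant nonlocal mean curvature, are analytic.*

To our knowledge Theorems A, C(a) and D are new even for the kernel $|x|^{-n-2s}$. Theorem C(b) is new for general kernels. Unlike [ABBM], we do not identify the domain of holomorphy of $u/d^s$.

### Method

We show that $L$, written in new coordinates, depends holomorphically on the coordinate map, in norms for which the linearized problems satisfy a priori estimates. The parameter trick [An], localized as in [EPS, KRS], then gives analyticity along the boundary. For free boundaries we combine it with the partial hodograph transform [KN].

Analyticity across the boundary needs a second argument. We integrate out the tangential variables and obtain a scalar Riemann–Hilbert problem, as in Carleman's solution of the Abel equation [Ca]. Solving it leaves a Volterra equation of infinite order in the tangential derivatives. We solve that equation with a weighted norm of the kind Nagumo used for the Cauchy–Kovalevskaya theorem.

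## 2. Preliminaries

Write $x=(x',x_n)$, $H=\{x_n>0\}$, and $[\,\cdot\,]_\gamma$ for Hölder seminorms. The function $y_{n+}^a$ equals $y_n^a$ in $H$ and zero elsewhere. We use three known facts about $L$.

**(F1)** ([RS2]; [FR, Chapter 2].) Let $\gamma>0$ with $\gamma,\gamma+2s\notin\mathbb N$. In every dimension,
$$\|w\|_{C^{2s+\gamma}(B_{1/2})}\le C\big(\|Lw\|_{C^\gamma(B_1)}+\|w\|_{L^\infty(B_1)}+\|w\|_{L^1_{2s}}\big).$$

**(F2)** ([RS3, Theorem 1.2].) If $\partial\Omega\cap B$ is $C^{1,\alpha_0}$ with $0<\alpha_0<s$, and $u$ is a bounded solution of (1.1), then $u/d^s\in C^{\alpha_0}_{\rm loc}(\overline\Omega\cap B)$.

**(F3)** ([RS2, §4].) If $w$ is continuous, $w=0$ off $H$, $Lw=0$ in $H$, and $|w|\le C(1+|x|)^\gamma$ with $\gamma<2s$, then $w=cx_{n+}^s$.

The function $t_+^s$ is $s$-harmonic on $(0,\infty)$. By polar coordinates,
$$\mathrm{p.v.}\int(x_n^s-y_{n+}^s)\,k(x-y)\,dy=0\qquad(x\in H)\tag{2.1}$$
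for every even, continuous, complex-valued $k$ that is homogeneous of degree $-n-2s$.

The kernel $K$ extends holomorphically to a cone $\{|\mathrm{Im}\,z|<c|\mathrm{Re}\,z|\}$, where it remains even and homogeneous. Hence there is a fixed complex neighbourhood $\mathcal O$ of $\overline B_3$ such that
$$g=0\text{ in }B_4\quad\Longrightarrow\quad Lg\text{ is holomorphic in }\mathcal O,\quad \sup_{\mathcal O}|Lg|\le C\|g\|_{L^1_{2s}}.\tag{2.2}$$
In local arguments we may therefore cut off $u$, shrink $B$, and assume that $u$ is bounded with compact support.

We use the standard fact that a locally bounded map into a (weighted) Hölder space is holomorphic if its point evaluations are. An operator $A$ is *bounded below* if $\|\xi\|\le C\|A\xi\|$ for all $\xi$. The next lemma requires no surjectivity.

**Lemma 1.** *Let $\mathcal X,\mathcal Y$ be complex Banach spaces. Let $\mathcal F$ be holomorphic near $(0,0)\in\mathbb C^m\times\mathcal X$ with values in $\mathcal Y$, and let $D_\xi\mathcal F(0,0)$ be bounded below. Suppose that $\lambda\mapsto\xi_\lambda\in\mathcal X$ is continuous near $0\in\mathbb R^m$, with $\xi_0=0$ and $\mathcal F(\lambda,\xi_\lambda)=0$. Then $\xi_\lambda$ extends holomorphically near $0\in\mathbb C^m$.*

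*Proof.* For small $\lambda$, the operators $A(\lambda)=D_\xi\mathcal F(\lambda,\xi_\lambda)$ are uniformly bounded below. With $\Delta=\xi_{\lambda+h}-\xi_\lambda$, Taylor's formula gives
$$A(\lambda)\Delta=-D_\lambda\mathcal F\,h+O(|h|^2+\|\Delta\|^2).$$
By continuity, $\|\Delta\|\le C|h|$ for small $h$. The difference quotients are then Cauchy, and $A\,\partial_i\xi=-\partial_{\lambda_i}\mathcal F$.

Whenever $A(\lambda)x(\lambda)=y(\lambda)$ with $A,y\in C^k$, difference quotients and induction on $k$ give $x\in C^k$. So $\xi\in C^k$ implies $\xi\in C^{k+1}$, and $\xi$ is smooth.

Fix a small $\lambda$ and a real unit vector $e$. Consider the formal series $a(t)=t+\sum_{k\ge1}\|\partial_e^k\xi_\lambda\|t^k/k!$. Cauchy's estimates give $\|D^j\mathcal F\|\le M^jj!$, uniformly near $(0,0)$. Comparing Taylor coefficients in $\mathcal F(\lambda+te,\xi_{\lambda+te})=0$ shows that $a$ is majorized coefficientwise by $Ct+C\sum_{j\ge2}(Ma)^j$.

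By induction, $a$ is majorized by the analytic solution of $b=Ct+C(Mb)^2/(1-Mb)$ with $b(0)=0$. Thus $\|\partial_e^k\xi_\lambda\|\le C_1^kk!$ for $k\ge1$, uniformly in $\lambda$ and $e$. This proves analyticity. ∎

### Function spaces

Fix $0<\alpha<s$. Let $Z$ and $Y$ be the spaces of complex functions on $\overline H$ and $H$, respectively, with finite norms
$$\|g\|_Z=|g(0)|+\|\nabla g\|_\infty+[g]_Z,\qquad [g]_Z=[\nabla g]_{\alpha;H}+\sup_{x\in H}x_n^{s-\alpha}[\nabla g]_{s;B_{x_n/2}(x)},$$
$$\|g\|_Y=\sup_{x\in H}x_n^{s-\alpha}\Big(|g(x)|+x_n^{1-s}[g]_{1-s;B_{x_n/4}(x)}\Big).$$
Let $Z_0\subset Z$ consist of the functions vanishing on $\partial H$. Let $X\subset Z$ consist of those supported in $\overline B_1$, and put $X_0=X\cap Z_0$. On $X$ the seminorm $[\,\cdot\,]_Z$ is equivalent to the norm.

We extend $g\in Z$ to $\mathbb R^n$ by $g(x',-t)=3g(x',t)-2g(x',2t)$. This preserves affine functions, and it preserves the $C^\alpha$ norm of the gradient up to a constant. Define
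$$\mathcal L\xi=L(y_{n+}^{s-1}\xi)\big|_H\qquad(\xi\in Z).$$

## 3. Holomorphic dependence on the coordinates

Fix a radial $\varphi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. In this section $z=x-y$.

**Lemma 2.** *Let $0<\beta<1$. Let $W$ be a convex open subset of $\mathbb R^n$ or of $\partial H$, and let $\nabla$ be the gradient along $W$. Let $G(x,y)$ be $C^1$ in $x\in W$ for $x\ne y$. Suppose that for each $x\in W$ there is an odd function $G_x$ on $\mathbb R^n\setminus\{0\}$, of class $C^1$ in the directions of $W$, with $G_x$ and $\nabla G_x$ locally bounded, such that*
$$|G(x,y)-G_x(z)|+|z|\,|\nabla_xG(x,y)-(\nabla G_x)(z)|\le M|z|^{\beta-n}\qquad(0<|z|\le\rho_0).$$
*Then $T(x)=\mathrm{p.v.}\int\varphi(z/\rho_0)G(x,y)\,dy$ satisfies $|T|\le CM\rho_0^\beta$ and $[T]_{\beta;W}\le CM$.*

*Proof.* For $\rho=2^{-k}\rho_0$, $k\ge0$, put $\varphi_\rho(z)=\varphi(z/\rho)-\varphi(2z/\rho)$ and $T_\rho=\int\varphi_\rho G\,dy$. We have $\int\varphi_\rho G_x=0$ by oddness, and also $\int\nabla(\varphi_\rho G_x)=0$. Subtracting these integrals gives $|T_\rho|+\rho|\nabla T_\rho|\le CM\rho^\beta$. Now sum over $\rho$, using $\sum_\rho\min(\rho^\beta,\rho^{\beta-1}\epsilon)\le C\epsilon^\beta$. ∎

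Let $\mathcal U$ be a small ball about the identity map in $Z^n$. For $\Phi\in\mathcal U$ and $\eta\in Z_0$, put $w=y_{n+}^{s-1}\eta$ and
$$K_\Phi(x,y)=K(\Phi(x)-\Phi(y))\det D\Phi(y),\qquad \mathcal N(\Phi,\eta)(x)=\mathrm{p.v.}\int(w(x)-w(y))K_\Phi(x,y)\,dy .$$
A real $\Phi\in\mathcal U$ is a diffeomorphism of $\mathbb R^n$, and then
$$\mathcal N(\Phi,\eta)=\big(L(w\circ\Phi^{-1})\big)\circ\Phi\quad\text{in }H.\tag{3.1}$$
To see that the principal values agree, note that the integrand is an odd function of $z$ of size $O(|z|^{1-n-2s})$ plus a locally integrable function. The set $\Phi^{-1}(B_\epsilon(\Phi(x)))$ differs from an ellipsoid centred at $x$ by a set of measure $O(\epsilon^{n+s})$. The resulting error is $O(\epsilon^{1-s})$. Note also that $w\circ\Phi^{-1}$ depends only on $\Phi|_H$.

**Proposition 3.** *The map $\mathcal N:\mathcal U\times Z_0\to Y$ is holomorphic.*

*Proof.* For a matrix $A$ near $I$, put $K_A(z)=K(Az)\det A$. By homogeneity,
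$$|K_\Phi(x,y)-K_{D\Phi(x)}(z)|+|z|\,|\nabla_xK_\Phi(x,y)-(\nabla K_{D\Phi(x)})(z)|\le C|z|^{-n-2s}\operatorname*{osc}_{[x,y]}D\Phi.\tag{3.2}$$

Let $\|\eta\|_Z\le1$. Fix $\bar x\in H$, and put $a=\bar x_n$, $q=(\bar x',0)$ and $W=B_{a/4}(\bar x)$. Write $\eta=cy_n+\eta_1$ with $c=\partial_n\eta(q)$. Then
$$|\nabla\eta_1(y)|\le\min(2,|y-q|^\alpha),\qquad|\eta_1(y)|\le y_n|y-q|^\alpha .$$
By (2.1), $\mathcal N(\Phi,\eta)$ is the sum of the integrals of $G=(v(x)-v(y))k(x,y)$ for the two pairs
$$(v,k)=\big(cy_{n+}^s,\ K_\Phi-K_{D\Phi(\bar x)}\big),\qquad (v,k)=\big(y_{n+}^{s-1}\eta_1,\ K_\Phi\big).$$
Let $k_x(z)$ be obtained from $k$ by replacing $K_\Phi$ with $K_{D\Phi(x)}$. Put $m=\sup_{x\in W,\,z\neq0}|z|^{n+2s}(|k_x|+|z||\nabla k_x|)$. On $B_{a/2}(\bar x)$ we have:

- for the first pair, $|\nabla v|\le Ca^{s-1}$, $[\nabla v]_s\le Ca^{-1}$ and $m\le Ca^\alpha$;
- for the second pair, $|\nabla v|\le Ca^{s-1}\min(1,a^\alpha)$, $[\nabla v]_s\le Ca^{\alpha-1}$ and $m\le C$.

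For $x\in W$ and $|z|\le a/4$, the oscillation in (3.2) is at most $Ca^{\alpha-s}|z|^s$. So Lemma 2 applies with $G_x(z)=(\nabla v(x)\cdot z)k_x(z)$, $\beta=1-s$, $\rho_0=a/4$ and
$$M=C\big(a^{\alpha-s}\sup|\nabla v|+m[\nabla v]_s\big)\le Ca^{\alpha-1}.$$

For $|z|\ge a/8$ we bound the oscillation by $C|z|^\alpha$. For the first pair, $|v(x)-v(y)|\le|z|^s$ and $|k|+|z||\nabla_xk|\le C|z|^{\alpha-n-2s}$. For the second pair, $|v(x)-v(y)|\le C|z|^{s+\alpha}$. In both cases
$$|G|+a|\nabla_xG|\le C|z|^{\alpha-s-n}.$$
Since $\alpha<s$, the integral of $(1-\varphi(z/\rho_0))G$ is $O(a^{\alpha-s})$, with gradient $O(a^{\alpha-s-1})$.

Together these bounds give $\|\mathcal N(\Phi,\eta)\|_Y\le C\|\eta\|_Z$. For fixed $x$, the truncated integrals are holomorphic in $(\Phi,\eta)$ and converge locally uniformly. This proves the proposition. ∎

Clearly $\mathcal N(\mathrm{id},\cdot)=\mathcal L$ on $Z_0$. The derivative in $\Phi$ is given by the same operator.

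**Lemma 4.** *The operator $\mathcal L$ annihilates affine functions. For $\xi\in X$,*
$$D_\Phi\mathcal N(\mathrm{id},y_n)[\xi e_n]=-s\mathcal L\xi .$$

*Proof.* We have $L[(e\cdot x+c)_+^s]=0$ where $e\cdot x+c>0$. The map $(e,c)\mapsto(e\cdot x+c)_+^s\in L^1_{2s}$ is $C^1$ near $(e_n,0)$. Differentiating there gives the first claim.

For the second claim, differentiation of $K_\Phi$ gives
$$\mathrm{p.v.}\int(x_n^s-y_{n+}^s)\,\partial_{y_n}\big[K(x-y)(\xi(y)-\xi(x))\big]\,dy .$$
Integrate by parts. The term on $\partial B_\epsilon(x)$ is $O(\epsilon^{1-s})$ because its leading part is odd, and the term at infinity vanishes. What remains is
$$s\,\mathrm{p.v.}\int y_{n+}^{s-1}(\xi(y)-\xi(x))K(x-y)\,dy=-s(\mathcal L\xi-\xi\,\mathcal L1)=-s\mathcal L\xi.\qquad∎$$

## 4. The linear estimate

Related Neumann problems are studied in [RW2]. We prove the weighted estimate that we need by blow-up, in the style of [Sim, RS2].

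**Proposition 5.** *Let $\mathcal B=\nabla_{x'}$, or let $\mathcal B=b\cdot\nabla$ with $b\in\mathbb R^n$ and $b_n\neq0$. Then*
$$[\xi]_Z\le C\big(\|\mathcal L\xi\|_Y+[\mathcal B\xi]_{\alpha;\partial H}\big)\qquad(\xi\in Z).$$

*Proof.* We may take $\xi$ real. For $q\in\partial H$, let $\ell_q$ be the first-order Taylor polynomial of $\xi$ at $q$, and set
$$S(\xi)=\sup_{q\in\partial H,\ y\in H}\frac{|\xi(y)-\ell_q(y)|}{|y-q|^{1+\alpha}}<\infty .$$

*Step 1: reduction to $S$.* Let $N=S(\xi)+\|\mathcal L\xi\|_Y$, $x\in H$ and $q=(x',0)$. Apply (F1), rescaled to $B_{x_n/4}(x)$, to $y_{n+}^{s-1}(\xi-\ell_q)$. By Lemma 4, and since $\alpha<s$, we get
$$|\nabla\xi-\nabla\xi(q)|+x_n^s[\nabla\xi]_s\le CNx_n^\alpha\quad\text{on }B_{x_n/8}(x).$$
Comparing two Taylor polynomials on a half-ball gives $[\nabla\xi]_{\alpha;\partial H}\le CS(\xi)$. These two bounds imply $[\xi]_Z\le CN$. It remains to bound $S(\xi)$.

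*Step 2: blow-up.* Suppose that $S(\xi_k)=1$ while $\|\mathcal L\xi_k\|_Y+[\mathcal B\xi_k]_{\alpha;\partial H}\to0$. All three quantities are invariant under horizontal translations, subtraction of affine functions, and the scaling $\xi\mapsto\rho^{-1-\alpha}\xi(\rho\,\cdot)$. So we may assume that $\xi_k(0)=0$, $\nabla\xi_k(0)=0$ and $\sup_{|y|=1}|\xi_k|\ge\frac12$.

By Step 1, a subsequence converges in $C^1_{\rm loc}(\overline H)$ to some $\xi\not\equiv0$, and $y_{n+}^{s-1}\xi_k$ converges in $L^1_{2s}$. The limit satisfies
$$[\nabla\xi]_\alpha\le C,\qquad \xi(0)=0,\quad\nabla\xi(0)=0,\qquad\mathcal L\xi=0,\qquad\mathcal B\xi=0\text{ on }\partial H.$$
We claim that $\xi=0$ on $\partial H$. Granting this, $|x_n^{s-1}\xi|\le Cx_n^s|x|^\alpha$, and (F3) forces $\xi\equiv0$, a contradiction. The claim is clear when $\mathcal B=\nabla_{x'}$.

*Step 3: the oblique case.* For horizontal $h$, put $\theta=\xi(\cdot+h)+\xi(\cdot-h)-2\xi$. This function is bounded in $C^{1,\alpha}(\overline H)$. As in Step 1, (F1) gives $|D^2\xi|\le Cx_n^{\alpha-1}$. So $\theta\to0$ uniformly as $x_n\to\infty$.

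Suppose that $M=\sup\theta>0$. After passing to a limit of horizontal translates, we may assume that $\theta(0,t_0)=M$ for some $t_0\ge0$. Then $\nabla\theta(0,t_0)=0$; when $t_0=0$ this uses $b\cdot\nabla\theta=0$ and $b_n\ne0$. Hence $V=x_{n+}^{s-1}(M-\theta)$ is nonnegative and lower semicontinuous, $LV=0$ in $H$, and $V(0,t_0+t)=o(t^s)$ as $t\downarrow0$.

This contradicts Hopf's lemma, whose proof we recall. Let $D$ be the unit ball centred at $x_1=(0,t_0+1)$, and put $g=(1-|x-x_1|^2)_+^s+g_1$. Here $g_1\ge0$ is a bump function supported in $H\setminus\overline D$, where $\theta<M/2$. Restriction to lines shows that $L$ of the first term is constant in $D$. So $Lg<0$ in $D$ if $g_1$ is large.

For small $\epsilon$ we have $V\ge\epsilon g$ outside $D$. Evaluating $L$ at a negative minimum shows that $V\ge\epsilon g$ in $D$ as well. This contradicts $V(0,t_0+t)=o(t^s)$.

So $\theta\le0$, and likewise $\theta\ge0$. Thus $\xi(\cdot,0)$ is affine, and therefore zero. ∎

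## 5. Free boundaries: proof of Theorem C

Take $x_0=0$, $\nu(0)=e_n$ and $\alpha_0<s$. Put $\alpha_1=s\alpha_0$, and choose $\alpha<\alpha_1$ in the definitions of $Z$ and $Y$.

Call a function $g$ *admissible* in $\Omega$ if, near $0$, it is $C^2$ in $\Omega$ with $|D^2g|\le Cd^{\alpha_1-1}$. Such a function is $C^{1,\alpha_1}$ up to the boundary near $0$. By the chain rule, admissibility is preserved under composition with, and inversion of, admissible diffeomorphisms that map boundary to boundary.

**Lemma 6.** *Let $u$ solve (1.1), and let $c=u/d^s$ on $\partial\Omega$.*

*(i) If $c(0)>0$, then $u^{1/s}$ is admissible, with gradient $c^{1/s}\nu$ on $\partial\Omega$.*

*(ii) If $p$ is admissible, $p=0$ on $\partial\Omega$ and $\partial_np(0)>0$, then $p^{1-s}u$ is admissible.*

*Proof.* Let $x\in\Omega$ be near $0$, let $q$ be a nearest boundary point, and put $\ell(y)=(y-q)\cdot\nu(q)$. Near $q$ we have $|\operatorname{dist}(y,\Omega^c)-\ell_+(y)|\le C|y-q|^{1+\alpha_0}$. With (F2) and the boundedness of $u$, this gives
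$$|u-c(q)\ell_+^s|\le C|y-q|^{s+\alpha_1}\quad\text{in }\mathbb R^n.$$
Apply (F1) to this difference on $B_{d(x)/2}(x)$. We obtain $u=\ell^s(c(q)+e)$, where
$$|D^ke(x)|\le Cd(x)^{\alpha_1-k},\qquad k=0,1,2.$$
In (ii) we similarly have $p=\ell(|\nabla p(q)|+e_1)$, with the same bounds on $e_1$. So both $u^{1/s}$ and $p^{1-s}u$ have the form $\ell(\mathrm{const}+e_2)$, with the same bounds on $e_2$. Both claims follow. ∎

### Localization

Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and $\zeta\in C_c^\infty(B_6)$ equal to $1$ on $B_5$. For small $\lambda\in\mathbb R^n$, the diffeomorphism
$$T_\lambda(y)=y+\chi(y)(\lambda',\lambda_ny_n)$$
preserves $H$ and is the identity outside $B_1$.

Let $g$ be admissible in $H$ with $g(0)=0$, and put $g_r=g(r\,\cdot)/r$. Then $|D^2g_r|\le Cr^{\alpha_1}y_n^{\alpha_1-1}$ in $H\cap B_6$. This has two consequences.

- $\zeta\,(g_r-\nabla g(0)\cdot y)\to0$ in $Z$ as $r\to0$.
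- For fixed small $r$, the map $\lambda\mapsto g_r\circ T_\lambda-g_r\in X$ is continuous. Indeed, it is continuous in $C^1$, its Hessian is uniformly $O(y_n^{\alpha_1-1})$, and we can interpolate because $\alpha<\alpha_1$.

Let $\tilde f$ be holomorphic in $\mathcal O$, and let $\Phi,\Phi_0\in\mathcal U$ with $\Phi-\Phi_0\in X^n$. Let $R_{\tilde f}(\Phi)$ equal $\tilde f\circ\Phi-\tilde f\circ\Phi_0$ in $\overline H\cap B_2$, and zero elsewhere. This function is Lipschitz and supported in $\overline B_1$. So $R_{\tilde f}$ is holomorphic with values in $Y$, and it is bounded by $C\sup_{\mathcal O}|\tilde f|$.

### Proof of (a)

Normalize so that $Q(0,e_n)=1$. By Lemma 6, the map $x\mapsto(x',u^{1/s}(x))$ has an admissible local inverse $y\mapsto(y',\psi(y))$ on $\overline H$, with $\nabla\psi(0)=e_n$. Put
$$\psi_0=y_n+\zeta(\psi_r-y_n),\qquad\Phi_0=(y',\psi_0),\qquad\tilde u=y_{n+}^s\circ\Phi_0^{-1}.$$
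As $r\to0$, we have $\Phi_0\to\mathrm{id}$ in $Z^n$. The functions $\tilde u$ and $r^{-s}u(r\,\cdot)$ agree in $B_4$, and both tend to $y_{n+}^s$ in $L^1_{2s}$. By (2.2), $L\tilde u=\tilde f$ in $\Phi_0(H)\cap B_3$, where $\tilde f$ is holomorphic in $\mathcal O$ and $\sup_{\mathcal O}|\tilde f|\to0$.

For $\lambda'\in\mathbb C^{n-1}$ and $\xi\in X$, put
$$\Phi=\Phi_0+(\chi\lambda',\xi),\qquad P=(D\Phi)^{-T}e_n,$$
$$\mathcal F(\lambda',\xi)=\Big(\mathcal N(\Phi,y_n)-\mathcal N(\Phi_0,y_n)-R_{\tilde f}(\Phi),\ \ \Gamma(r\Phi,P)\Big)\in Y\times C^\alpha(\partial H\cap\overline B_2).$$
Here $\Gamma(x,P)$ is the holomorphic extension of $|P|^s-Q(x,P/|P|)$ near $(0,e_n)$. The map $\mathcal F$ is holomorphic near $(0,0)$.

For real $\lambda=(\lambda',0)$, take $\xi_\lambda=\psi_0\circ T_\lambda-\psi_0$. Then $\Phi=\Phi_0\circ T_\lambda$ on $\overline H$. Since $T_\lambda$ preserves $y_n$, we have $y_{n+}^s\circ\Phi^{-1}=\tilde u$. By (3.1), the first component of $\mathcal F$ vanishes. In $B_2$ this is the equation $L\tilde u=\tilde f$, and outside $B_1$ it holds because $\Phi=\Phi_0$. The second component vanishes by the boundary condition, since $P=(\nabla\tilde u^{1/s})\circ\Phi$.

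By Proposition 3 and Lemma 4, as $r\to0$ the operator $D_\xi\mathcal F(0,0)$ converges in norm to
$$\xi\mapsto(-s\mathcal L\xi,\ -b\cdot\nabla\xi),\qquad b=\nabla_P\Gamma(0,e_n)\in\mathbb R^n.$$
Here $b_n=s$, because $Q(0,P/|P|)$ is homogeneous of degree zero. By Proposition 5 the limit is bounded below on $X$. Hence so is $D_\xi\mathcal F(0,0)$ for small $r$.

By Lemma 1, $\xi_\lambda(0)=\psi_r(\lambda',0)$ is analytic in $\lambda'$. Its graph is $\partial\Omega/r$. ∎

### Proof of (b)

After cutting off $u$, each $u_i=\partial_iu$ solves a problem of the form (1.1). Let $c_i=u_i/d^s$ on $\partial\Omega$, and $\mathbf c=(c_1,\dots,c_n)$.

At a boundary point $q$, the gradients of $r^{-1-s}u(q+r\,\cdot)$ converge locally uniformly to $\mathbf c(q)(y\cdot\nu(q))_+^s$. The limit is curl free, so $\mathbf c(q)$ is parallel to $\nu(q)$. By hypothesis $\mathbf c(0)\ne0$, and we normalize so that $\mathbf c(0)=e_n$.

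Construct $\psi,\Phi_0,\Phi,P$ and $\xi_\lambda$ from $u_n$ exactly as in (a). For $i<n$, the function $g^i(y)=y_n^{1-s}u_i(y',\psi(y))$ is admissible by Lemma 6. On $\partial H$ it vanishes, and its normal derivative is $c_i/c_n=\nu_i/\nu_n$, evaluated at $(y',\psi(y))$. Hence $\eta_i=\zeta g^i_r\to0$ in $Z_0$.

Put $\eta_n=y_n$, and $\tilde u_i=(y_{n+}^{s-1}\eta_i)\circ\Phi_0^{-1}$ for $i\le n$. As in (a), $L\tilde u_i=\tilde f_i$ in $\Phi_0(H)\cap B_3$, with $\sup_{\mathcal O}|\tilde f_i|\to0$.

The unknowns are now $\xi\in X$ and $\xi^1,\dots,\xi^{n-1}\in X_0$; set $\xi^n=0$. Let $\mathcal F$ have the components
$$\mathcal N(\Phi,\eta_i+\xi^i)-\mathcal N(\Phi_0,\eta_i)-R_{\tilde f_i}(\Phi)\in Y\qquad(i\le n),$$
$$\partial_n(\eta_i+\xi^i)-P_i/P_n\in C^\alpha(\partial H\cap\overline B_2)\qquad(i<n).$$
As before, $\mathcal F$ is holomorphic, and it vanishes at $\xi_\lambda$ and $\xi^i_\lambda=\eta_i\circ T_\lambda-\eta_i$. As $r\to0$, its derivative in the unknowns at the origin converges in norm to
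$$\big(-s\mathcal L\xi,\ (\mathcal L\xi^i)_{i<n},\ (\partial_n\xi^i+\partial_i\xi)_{i<n}\big).$$
Apply Proposition 5 with $\mathcal B=\nabla_{x'}$, first to each $\xi^i$ and then to $\xi$. This shows that the limit is bounded below. Lemma 1 finishes the proof as in (a). ∎

## 6. Fixed boundaries: interior and tangential analyticity

**Lemma 7.** *Let $u\in L^1_{2s}$ be smooth near a point. Then $u$ is analytic near that point if and only if $Lu$ is.*

*Proof.* After a cutoff and a translation, $u\in C_c^\infty(H\cap B_1)$. Let $\chi_1$ be a bump function equal to $1$ near the point and supported in a small ball around it. Put $S_\lambda=\mathrm{id}+\chi_1\lambda$ and $\eta_\lambda=y_n^{1-s}\,u\circ S_\lambda\in X_0$. Then
$$\mathcal N(S_\lambda,\eta_\lambda)=(Lu)\circ S_\lambda .$$
If $u$ is analytic near the point, the left side is analytic in $\lambda$ by Proposition 3. If $Lu$ is analytic, the right side is holomorphic in $\lambda$ with values in $Y$, and then $\eta_\lambda$ is analytic by Lemma 1 and Proposition 5. In either case, evaluate at the point. ∎

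Now let $u$ be as in Theorem A. Near $0$, write $\Omega=\{x_n>\psi(x')\}$, where $\psi$ is analytic, $\psi(0)=0$ and $\nabla\psi(0)=0$. By Lemma 6(ii), $g(y)=y_n^{1-s}u(y',y_n+\psi(y'))$ is admissible. Put
$$\Psi=\mathrm{id}+\zeta(y)\psi_r(y')e_n,\qquad\eta=\zeta g_r,\qquad v=y_{n+}^{s-1}\eta,\qquad\tilde u=v\circ\Psi^{-1}.\tag{6.1}$$
Then $\tilde u=r^{-s}u(r\,\cdot)$ in $B_4$. So $L\tilde u=\tilde f$ in $\Psi(H)\cap B_3$, with $\tilde f$ holomorphic in $\mathcal O$. For small $r$ the function $\psi_r$ is holomorphic near $\{|y'|\le3\}$. Hence $\Phi_\lambda=\Psi\circ T_\lambda\in\mathcal U$ is defined and holomorphic for small complex $\lambda$.

**Lemma 8.** *For small $r$,*
$$\lambda\mapsto\eta_\lambda:=y_n^{1-s}\,v\circ T_\lambda\in Z_0\ \text{ extends holomorphically near }0\in\mathbb C^n.\tag{T}$$

*Proof.* The function $\xi_\lambda=\eta_\lambda-\eta=(1+\chi\lambda_n)^{s-1}\eta\circ T_\lambda-\eta$ is continuous in $\lambda$ with values in $X_0$. By (3.1), it is a zero of
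$$\mathcal F(\lambda,\xi)=\mathcal N(\Phi_\lambda,\eta+\xi)-\mathcal N(\Psi,\eta)-R_{\tilde f}(\Phi_\lambda).$$
As $r\to0$, the operator $D_\xi\mathcal F(0,0)=\mathcal N(\Psi,\cdot)$ converges in norm to $\mathcal L$. This limit is bounded below on $X_0$ by Proposition 5. Apply Lemma 1. ∎

## 7. Fixed boundaries: analyticity in the normal direction

Fix $r$, write $\psi$ for $\psi_r$, and write $x=(x',t)$. Call a function on $H$ *analytic at $0$* if, near $0$, it is the restriction of a function holomorphic near $0\in\mathbb C^n$.

**Proposition 9.** *Let $\Psi$ be as in (6.1). Let $\eta\in Z_0$ have compact support, put $v=y_{n+}^{s-1}\eta$ and $\tilde u=v\circ\Psi^{-1}$, and assume (T). Then $t^{-s}v$ is analytic at $0$ if and only if $(L\tilde u)\circ\Psi$ is.*

Evaluate (T) at $y=(0,t)$ with $0<t<\frac12$. The function $v(\lambda',(1+\lambda_n)t)=t^{s-1}\eta_\lambda(0,t)$ is holomorphic in $\lambda$ on a fixed ball, and it is bounded by $Ct^s$. These extensions agree on overlaps. So for some $\varepsilon>0$,
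$$v\text{ is holomorphic and }|v(x',\tau)|\le C|\tau|^s\quad\text{for }|x'|<\varepsilon,\ \ 0<|\tau|<\varepsilon,\ \ |\arg\tau|<\varepsilon.\tag{7.1}$$
We must pass from this sector to a full disc.

### Step 1: integrating out the tangential variables

We need an auxiliary complex order. Put $K_\sigma(z)=K(z)(z\cdot z)^{s-\sigma}$, which is even and homogeneous of degree $-n-2\sigma$. Here $\sigma$ ranges over
$$\Sigma=\{-\tfrac14<\mathrm{Re}\,\sigma<\tfrac{1+s}2,\ |\mathrm{Im}\,\sigma|<1\}.$$
For $\xi\in\mathbb R^{n-1}$, put
$$k_\sigma(x';\rho,\xi,\vartheta)=K_\sigma\Big(\xi,\ \vartheta+\frac{\psi(x'+\rho\xi)-\psi(x')}{\rho}\Big).$$
This is unchanged when $(\rho,\xi,\vartheta)$ is replaced by its negative.

Choose $R\ge1$ large, and then $r_0<\min(\varepsilon,1)/4$ small. Since $\nabla\psi(0)=0$, we can arrange that $k_\sigma$ is bounded, and holomorphic in $(\sigma,x',\rho,\vartheta)$, for $|x'|\le r_0$ in each of the two ranges
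$$|\xi|=1,\ \ |\vartheta|\le2/R,\ \ |\rho|\le r_0;\qquad\qquad|\xi|\le R,\ \ \vartheta=1,\ \ |\rho|\le r_0/R.$$
Put $\delta=r_0/(4R)$. For holomorphic $\phi$, write $\|\phi\|_{x',\ell}=\sup_{|z'-x'|\le\ell}|\phi(z')|$. For real $h$ with $0<|h|<2\delta$, define
$$P_\sigma(h)\phi(x')=\int_{|w|<r_0/2}K_\sigma\big(w,\ h+\psi(x'+w)-\psi(x')\big)\,\phi(x'+w)\,dw .$$

Define operators $a_j$ and $g_{jk}$ by the Taylor expansions
$$\int_{|\xi|<R}k_\sigma(x';\rho,\xi,1)\phi(x'+\rho\xi)\,d\xi=\sum_j\rho^ja_j\phi(x'),$$
$$\int_{S^{n-2}}k_\sigma(x';\rho,\xi,\vartheta)\phi(x'+\rho\xi)\,d\xi=\sum_{j,k}\rho^j\vartheta^kg_{jk}\phi(x').$$
They are differential operators in $x'$ of order at most $j$, with coefficients holomorphic in $(\sigma,x')$. The symmetry of $k_\sigma$ gives $g_{jk}=0$ when $j-k$ is odd. For $0<\ell\le r_0$, Cauchy's estimates give
$$|a_j\phi(x')|\le C(R/\ell)^j\|\phi\|_{x',\ell},\qquad|g_{jk}\phi(x')|\le C\ell^{-j}(R/2)^k\|\phi\|_{x',\ell}.\tag{7.2}$$

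Substitute $w=h\xi$ in the region $|w|<R|h|$, and use polar coordinates in the rest. This gives
$$P_\sigma(h)=|h|^{-1-2\sigma}\sum_jh^ja_j+\sum_{j-k\text{ even}}g_{jk}\,h^k\int_{R|h|}^{r_0/2}\rho^{\,j-k-2-2\sigma}\,d\rho .$$
Put $m=j-k-1-2\sigma$. Because $j-k$ is even, for $m\neq0$ we have
$$h^k\int_{R|h|}^{r_0/2}\rho^{m-1}d\rho=\frac{(r_0/2)^m}{m}\,h^k-\frac{R^m}{m}\,|h|^{-1-2\sigma}h^j.$$
On $\Sigma$, the number $|m|$ is bounded away from zero unless $j=k+2$. In that case $m=0$ only for $\sigma=\frac12$, and the expression then equals $h^k\log(r_0/(2R))-h^{j-2}\log|h|$.

By (7.2), all the resulting series converge geometrically. We draw two conclusions. First,
$$P_\sigma(h)=|h|^{-1-2\sigma}(A_0^\sigma+hA_1^\sigma)+P^\sharp_\sigma(h),\tag{7.3}$$
where every term is holomorphic in $\sigma\in\Sigma$, and $|P^\sharp_\sigma(h)\phi(x')|\le C|h|^{-s}\big|\log|h|\big|\,\|\phi\|_{x',r_0}$.

For the second conclusion, call an index $j$ *exceptional* if $s=\frac12$ and $j\ge2$. Put $\kappa_j(h)=h^{j-2}\log|h|$ for exceptional $j$, and $\kappa_j(h)=|h|^{-1-2s}h^j$ otherwise. Then
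$$P_s(h)=\sum_{j\ge0}\kappa_j(h)A_j+J(h),\qquad|A_j\phi(x')|\le C(R/\ell)^j\|\phi\|_{x',\ell}.\tag{7.4}$$
Here $J(h)$ collects the terms that are nonnegative integer powers of $h$. The function $J(h)\phi(x')$ is holomorphic for $|x'|<r_0$ and complex $|h|<2\delta$, and it is bounded by $C\|\phi\|_{x',r_0}$.

The $A_j$ are differential operators in $x'$ with holomorphic coefficients. Summing the terms with $j=0$ shows that $A_0$ is multiplication by
$$A_0(x')=\int_{\mathbb R^{n-1}}K\big(\xi,1+\nabla\psi(x')\cdot\xi\big)\,d\xi,\qquad A_0(0)>0 .$$

### Step 2: a one-dimensional representation

We claim that, for small real $x$ with $t>0$,
$$-(L\tilde u)(\Psi(x))=\sum_{j\ge0}\int_0^\delta\kappa_j(\tau-t)\,A_jv(x',\tau)\,d\tau+G_0(x),\tag{7.5}$$
with $G_0$ holomorphic near $0$. For $j=0,1$, the kernel $\kappa_j$ is understood as the distribution obtained from $|h|^{-1-2\sigma}h^j$ by analytic continuation in $\sigma$. That continuation has no pole in $\Sigma\setminus\{0\}$.

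Put $q=\Psi(x)$. For $\mathrm{Re}\,\sigma<0$, the integral $\int K_\sigma(z)\tilde u(q+z)\,dz$ equals
$$\int K_\sigma(z)\Big(\tilde u(q+z)-\mathbf 1_{|z|<1}\big(\tilde u(q)+\nabla\tilde u(q)\cdot z\big)\Big)dz-\frac{\tilde u(q)}{2\sigma}\int_{S^{n-1}}K .$$
So it continues to $\Sigma\setminus\{0\}$, with value $-L\tilde u(q)$ at $\sigma=s$.

In the same integral, change variables by $q+z=\Psi(y)$. Let $\mathcal C=\{|y'|<r_0/2,\ 0<y_n<\delta\}$. The region $(x',0)+\mathcal C$ contributes
$$\int_0^\delta P_\sigma(\tau-t)v(\cdot,\tau)(x')\,d\tau .$$
By (7.3), this continues to $\sigma=s$. By (7.4), its value there is the sum in (7.5) plus a function holomorphic near $0$.

The remaining region contributes an entire function of $\sigma$. For $\lambda=(x',0)$, the map $T_\lambda$ sends $\mathcal C$ onto $(x',0)+\mathcal C$. So at $\sigma=s$ this contribution equals
$$\int_{H\setminus\mathcal C}K\big(\Phi_\lambda(y)-\Psi(x)\big)\,y_n^{s-1}\eta_\lambda(y)\det D\Phi_\lambda(y)\,dy .$$
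This is holomorphic in $x$ near $0$, by (T) and because $|y|\ge\delta$ on $H\setminus\mathcal C$. This proves (7.5).

### Step 3: a Riemann–Hilbert problem

On $\mathbb C\setminus(-\infty,0]$, put $E_j(h)=h^{j-2}\log h$ for exceptional $j$, and $E_j(h)=h^{j-1-2s}$ otherwise. For $|x'|<r_0$, $|z|<\delta/2$ and $z\notin[0,\infty)$, define the holomorphic function
$$F(x',z)=\sum_{j\ge0}\int_0^\delta E_j(\tau-z)\,A_jv(x',\tau)\,d\tau .$$
The series converges geometrically, because $|A_jv|\le C(4\delta)^{-j}|\tau|^s$ and $|E_j(h)|\le C(2\delta)^j|h|^{-1-2s}$ for $|h|\le2\delta$.

When $\pm\mathrm{Im}\,z\ge0$, use (7.1) to replace $[0,\delta]$ by the segment from $0$ to $\delta e^{\mp i\varepsilon/2}$, followed by the circular arc to $\delta$. On this path $|\tau-z|\ge c(|\tau|+|z|)$. Hence $F$ has continuous boundary values $F_\pm$ at $z=t\pm i0$ for $t>0$, and
$$|F(x',z)|\le C|z|^{-s}.\tag{7.6}$$

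Put $\mu=ie^{-i\pi s}/(2\sin\pi s)$. Then $\mu+\bar\mu=1$ and $\bar\mu=-e^{2\pi is}\mu$. As distributions,
$$\mu E_j(h-i0)+\bar\mu E_j(h+i0)=\kappa_j(h),\qquad E_j(h-i0)-E_j(h+i0)=\gamma_j\,\frac{h_-^{\,j-1-2s}}{\Gamma(j-2s)}.\tag{7.7}$$
Here $\gamma_j=-2\pi i(-1)^j(j-2)!$ for exceptional $j$, and $\gamma_j=2\pi i/\Gamma(1+2s-j)$ otherwise. In all cases $\gamma_0\ne0$ and $|\gamma_j|\le Cj!$.

For $s\neq\frac12$, the identities (7.7) follow from $(h\pm i0)^a=h_+^a+e^{\pm i\pi a}h_-^a$; see [Hö, §3.2]. For $s=\frac12$ they follow by continuity in $s$ when $j\le1$, and directly when $j\ge2$.

By (7.5) and (7.7), $-(L\tilde u)\circ\Psi=\mu F_++\bar\mu F_-+G_0$. We claim that
$$(L\tilde u)\circ\Psi\text{ is analytic at }0\iff t^s(F_+-F_-)\text{ is analytic at }0.\tag{7.8}$$
Identities for real $x'$ extend to complex $x'$ by the identity theorem, and we use this below.

Suppose that $\mu F_++\bar\mu F_-=G$, with $G$ holomorphic near $0$. Then $e^{-i\pi s}(F_+-G)=e^{i\pi s}(F_--G)$. So $\Theta=(-z)^s(F-G)$ is continuous across the cut, and it is bounded by (7.6). By Morera's theorem and removal of singularities, $\Theta$ is holomorphic near $0$. Moreover
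$$F_+-F_-=2i\sin(\pi s)\,t^{-s}\Theta .$$

Conversely, suppose that this last identity holds with $\Theta$ holomorphic near $0$. Then $G=F-(-z)^{-s}\Theta$ has no jump and is $O(|z|^{-s})$, so it is holomorphic near $0$. Since $\mu e^{i\pi s}+\bar\mu e^{-i\pi s}=0$, we get $\mu F_++\bar\mu F_-=G$. This proves (7.8).

### Step 4: a Volterra equation

Let $I^a$ denote convolution in $t$ with $t_+^{a-1}/\Gamma(a)$. These operators form a group on distributions supported in $[0,\infty)$.

By (7.1), the function
$$I^{2-2s}v=\frac{t^{2-2s}}{\Gamma(2-2s)}\int_0^1(1-\theta)^{1-2s}v(x',\theta t)\,d\theta$$
is holomorphic and $O(|t|^{2-s})$ in the sector. By Cauchy's estimates, its first two $t$-derivatives are $O(t^{1-s})$ and $O(t^{-s})$ for $t>0$. Differentiating twice therefore produces no mass at $t=0$, and
$$I^{-2s}v=t_+^{-s}V,$$
where $V$ is bounded and continuous for $0<t<\delta$, and holomorphic in $x'$.

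The $A_j$ commute with $I^a$. So (7.7) gives
$$t^s(F_+-F_-)=t^s\sum_{j\ge0}\gamma_jI^j\big(t_+^{-s}A_jV\big)=\gamma_0A_0(x')\,(V+\mathcal TV),\tag{7.9}$$
where
$$\mathcal TV(x',z)=\sum_{j\ge1}\frac{\gamma_j\,z^j}{\gamma_0A_0(x')(j-1)!}\int_0^1(1-\theta)^{j-1}\theta^{-s}(A_jV)(x',\theta z)\,d\theta .$$

Take $r_1<\delta/2$ so small that $|A_0|\ge A_0(0)/2$ for $|x'|\le r_1$. For $\Lambda\ge1$, put
$$\Delta(x',z)=r_1-|x'|-\Lambda|z|,\qquad\mathcal D=\{\Delta>0\}\subset\mathbb C^n,\qquad\|V\|_*=\sup_{\mathcal D}\Delta|V| .$$
Fix $(x',z)\in\mathcal D$ with $z\ne0$, and use (7.4) with $\ell=\ell(\theta)=\Delta(x',\theta z)/2$. This gives
$$|A_jV(x',\theta z)|\le CR^j\ell^{-j-1}\|V\|_* .$$
Since $2\ell\ge\Lambda(1-\theta)|z|$, the $j$-th term of $\mathcal TV$ is at most
$$CjR\,(2R/\Lambda)^{j-1}\,\|V\|_*\;|z|\int_0^1\theta^{-s}\ell^{-2}\,d\theta .$$
The function $\theta^{-s}$ decreases and $\ell^{-2}$ increases. By Chebyshev's integral inequality,
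$$|z|\int_0^1\theta^{-s}\ell^{-2}d\theta\le\frac{|z|}{1-s}\int_0^1\ell^{-2}d\theta\le\frac{4}{(1-s)\Lambda\,\Delta(x',z)} .$$
Thus, for large $\Lambda$ independent of $r_1$,
$$\|\mathcal TV\|_*\le C\sum_{j\ge1}j(2R/\Lambda)^j\,\|V\|_*\le\tfrac12\|V\|_* .$$

So $1+\mathcal T$ is invertible on the space of holomorphic functions on $\mathcal D$ with finite norm. The same estimate holds for functions on $\mathcal D\cap\{z>0\}$ that are holomorphic only in $x'$. Hence $1+\mathcal T$ is injective on those functions of finite norm.

Suppose that $V+\mathcal TV$ is analytic at $0$. Shrink $r_1$ so that its holomorphic extension is bounded on $\mathcal D$, and apply $(1+\mathcal T)^{-1}$ to that extension. By injectivity, the resulting holomorphic function equals $V$ for $z>0$. So $V$ is analytic at $0$. The converse follows from the boundedness of $\mathcal T$. By (7.8) and (7.9), $(L\tilde u)\circ\Psi$ is analytic at $0$ if and only if $V$ is.

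Finally, $v=I^{2s}(t_+^{-s}V)$, and
$$I^{2s}t_+^{k-s}=\frac{\Gamma(k+1-s)}{\Gamma(k+1+s)}\,t_+^{k+s}\qquad(k\ge0).$$
These multipliers and their reciprocals grow at most polynomially in $k$. So $V$ is analytic at $0$ if and only if $t^{-s}v$ is. This proves Proposition 9. ∎

**Proof of Theorem A.** By Lemma 8 and Proposition 9, $u/(x_n-\psi(x'))^s$ extends analytically across the boundary near $0$. The signed distance to an analytic hypersurface is analytic near it. So $(x_n-\psi(x'))/d$ extends as a positive analytic function, and the theorem follows. ∎

**Proof of Corollary B.** Let $\phi\in\mathcal A(\overline\Omega)$, and localize $u=\omega^s\phi$ at a boundary point as in (6.1). Then $v=y_{n+}^s\phi_1$, where $\phi_1$ is smooth, and holomorphic near $\overline B_2$ for small $r$. Hence $\eta_\lambda=y_n(1+\chi\lambda_n)^s\phi_1\circ T_\lambda$ satisfies (T). Proposition 9, (2.2) and Lemma 7 give $L(\omega^s\phi)\in\mathcal A(\overline\Omega)$.

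Injectivity follows from the maximum principle. For $f\in\mathcal A(\overline\Omega)$, the weak solution $u$ is continuous [RS2]. By Theorem A and Lemma 7, $\phi=u/\omega^s\in\mathcal A(\overline\Omega)$. This proves surjectivity.

Compact subsets of $\mathbb R^n$ are polynomially convex in $\mathbb C^n$. So $\overline\Omega$ has a polynomially convex compact neighbourhood near which $\phi$ is holomorphic. By the Bernstein–Walsh–Siciak theorem [Sic], there are polynomials $p_N$ of degree at most $N$ with $|\phi-p_N|\le Ce^{-cN}$ on that neighbourhood. Cauchy's estimates give the same rate in the Lipschitz norm on $\overline\Omega$.

Since $\omega^s\in H^s(\mathbb R^n)$ and bounded Lipschitz functions are multipliers of $H^s$, we get $\|u-\omega^s\,\mathrm{Re}\,p_N\|_{H^s}\le Ce^{-cN}$. Céa's lemma completes the proof. ∎

## 8. Nonlocal minimal surfaces: proof of Theorem D

Now fix $\alpha$ with $2s<\alpha<\min(\alpha_0,1)$. For $\Xi$ in a small ball of $C^{1,\alpha}(\mathbb R^{n-1};\mathbb C^n)$, put $\Phi(y)=y+\Xi(y')$ and
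$$\mathcal H(\Xi)(x)=\mathrm{p.v.}\int\operatorname{sgn}(y_n)K_\Phi(x,y)\,dy,\qquad x\in\partial H .$$
By (3.2), Lemma 2 applies with $W=\partial H$, $\rho_0=1$, $\beta=\alpha-2s$ and $G_x(z)=-\operatorname{sgn}(z_n)K_{D\Phi(x)}(z)$. The rest of the integral is bounded together with its gradient. So $\mathcal H$ is holomorphic with values in $C^{\alpha-2s}(\mathbb R^{n-1})$.

For real $\Xi$ we have $\mathcal H(\Xi)=H_{\Phi(\{y_n<0\})}\circ\Phi$. This follows as in (3.1), the error between principal values now being $O(\epsilon^{\alpha-2s})$.

Since $\int_{\mathbb R}\operatorname{sgn}(y_n)(\partial_nK)(z',-y_n)\,dy_n=2K(z',0)$, we find
$$D\mathcal H(0)[\xi e_n]=2L'\xi,\qquad L'\xi(x')=\mathrm{p.v.}\int_{\mathbb R^{n-1}}(\xi(x')-\xi(y'))K(x'-y',0)\,dy' .$$
Fubini's theorem applies here after subtracting $\nabla\xi(x')\cdot z'\,\mathbf 1_{|z'|<1}$ from $\xi(x')-\xi(y')$. The subtracted term contributes nothing, by oddness.

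The operator $L'$ is in our class, in dimension $n-1$ and of order $1+2s<2$. Apply (F1) to it on $B_R$ and let $R\to\infty$. This gives $[\nabla\xi]_\alpha\le C[L'\xi]_{\alpha-2s}$. So $L'$ is bounded below on the space $X'$ of $C^{1,\alpha}$ functions supported in the closed unit ball of $\mathbb R^{n-1}$.

Near a boundary point, write $E=\{x_n<\psi(x')\}$ with $\psi(0)=0$ and $\nabla\psi(0)=0$. Restrict $\chi$ and $\zeta$ to $\mathbb R^{n-1}$. Put $\psi_0=\zeta\psi_r$, which tends to zero in $C^{1,\alpha}$, and $\tilde E=\{x_n<\psi_0(x')\}$.

The sets $\tilde E$ and $E/r$ agree in $B_4$, and $\mathbf 1_{\tilde E}-\mathbf 1_{E/r}\to0$ in $L^1_{2s}$. By (2.2) and scaling, $H_{\tilde E}=\tilde f$ on $\partial\tilde E\cap B_3$, where $\tilde f$ is holomorphic in $\mathcal O$ and $\sup_{\mathcal O}|\tilde f|\to0$.

For $\lambda'\in\mathbb C^{n-1}$ and $\xi\in X'$, put $\Xi=(\chi\lambda',\psi_0+\xi)$ and
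$$\mathcal F(\lambda',\xi)=\mathcal H(\Xi)-\mathcal H(\psi_0e_n)-R_{\tilde f}(\Phi).$$
Here $R_{\tilde f}$ is defined on $\partial H$ by the formula of Section 5, with $\Phi_0=\mathrm{id}+\psi_0e_n$.

For real $\lambda'$, let $\xi_{\lambda'}(y')=\psi_0(y'+\chi(y')\lambda')-\psi_0(y')$. This is continuous in $\lambda'$ with values in $X'$, because $\alpha<\alpha_0$. The corresponding $\Phi$ maps $\{y_n<0\}$ onto $\tilde E$, so $\mathcal F(\lambda',\xi_{\lambda'})=0$.

As $r\to0$, $D_\xi\mathcal F(0,0)$ converges in norm to $2L'$. So for small $r$, Lemma 1 shows that $\xi_{\lambda'}(0)=\psi_r(\lambda')$ is analytic. ∎
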